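# Witt rings and maximal 2-extensions of Pythagorean fields of infinite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** For Pythagorean fields with finitely many square classes, reduced Witt rings correspond bijectively to maximal pro-2 Galois groups. We show that both halves of this correspondence fail without the finiteness assumption.

We construct $2^{\aleph_0}$ countable Pythagorean fields with the same Witt ring and pairwise non-isomorphic maximal pro-2 Galois groups. For any given $n$, these groups can be chosen to share their $n$-th Zassenhaus quotient. We also prove that the reduced Witt ring of $\mathbb R(x,y)$ is not the Witt ring of any field.

The proofs use inverse limits of $\Delta$-Right Angled Artin groups, centralizers in pro-2 coproducts, and the topology of real places.

---

How much of a Galois group can be recovered from its small quotients? At the prime 2, this is a question about quadratic forms. Let $K$ be a field of characteristic different from 2, with Witt ring $W(K)$, and let $G_K$ be the maximal pro-2 quotient of its absolute Galois group. For formally real $K$, Mináč and Spira [MS] proved that $W(K)$ and the third Zassenhaus quotient of $G_K$ determine each other.

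In general $W(K)$ does not determine all of $G_K$. The fields $\mathbb F_5((t))$ and $\mathbb C((s))((t))$ have the same Witt ring, but their cyclotomic characters make their groups different. This cause disappears for formally real Pythagorean fields, whose 2-cyclotomic character is the sign character. These are exactly the fields with torsion-free Witt ring. For any formally real field $F$, the *reduced Witt ring* $W_{\rm red}(F)$ is the quotient of $W(F)$ by its torsion. Two questions arise.

**(A)** Does the Witt ring of a formally real Pythagorean field $K$ determine $G_K$?

**(B)** Is every reduced Witt ring $W_{\rm red}(F)$ the Witt ring of a Pythagorean field?

Both answers are positive when there are finitely many orderings, by Mináč [Min] for (A) and by Bröcker [Brö] and Craven [Cra] for (B). The structure theory behind (A) extends to fields of finite chain length [Jac], [Efr1] and to fields with the strong approximation property [Ers]. To our knowledge, both questions have remained open in general. We answer both in the negative.

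### Limits of $\Delta$-RAAGs

Let $\Delta$ be the group of order 2, and let $L=K(\sqrt{-1})$. Hamza, Maire, Mináč and Tân [HMMT] study a Pythagorean field of finite type through the index-two subgroup $G_L$. They show that $G_L$ is a pro-2 Right Angled Artin Group (RAAG), and that $G_K=G_L\rtimes\Delta$, where $\Delta$ inverts the standard generators up to conjugacy. They call such products $\Delta$-RAAGs. Their main step, based on the Kurosh subgroup theorem, is that this class is stable under coproducts.

We apply this description to infinitely many $\Delta$-RAAGs converging to a single one. The abelianization of the RAAG part is a torsion-free $\mathbb Z_2$-module. It records the 2-adic directions in which the convergence takes place, while the Witt ring sees these directions only to finite precision. In finite type no convergence occurs, so no such information exists.

### Our results

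We write $G_{(n)}$ for the $n$-th term of the Zassenhaus filtration of $G$.

**Theorem 1** (§2.3). *Let $n\ge3$. There is a family of $2^{\aleph_0}$ countable formally real Pythagorean fields $K$ such that:*

1. *the rings $W(K)$ are all isomorphic;*
2. *the quotients $G_K/G_{K,(n)}$ are all isomorphic;*
3. *the groups $G_K$ are pairwise non-isomorphic.*

*Moreover, the absolute Galois groups of these fields are pro-2 groups.*

Thus no Zassenhaus quotient plays, in infinite type, the role that the third one plays in finite type. Our answer to (B) also comes from the extension $L/K$. We use it to show that the space of real places of a Pythagorean field has dimension at most one.

**Theorem 2** (§3.3). *Let $F$ be a formally real field, finitely generated over $\mathbb R$, of transcendence degree at least $2$. Then $W_{\rm red}(F)$ is not isomorphic to the Witt ring of any field.*

The construction behind Theorem 1 also works at every prime, with trivial cyclotomic character.

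**Theorem 3** (§4.2). *Let $p$ be a prime and $n\geq 1$. There are $2^{\aleph_0}$ countable fields containing $\overline{\mathbb Q}$ whose absolute Galois groups are pro-$p$, pairwise non-isomorphic, and have isomorphic $n$-th Zassenhaus quotients.*

Let us indicate where the other ingredients come from. Inverse limits of spaces of orderings were introduced by Marshall [Mar], and limits of inertia elements were studied by Pop [Pop]. For earlier realizations of coproducts as Galois groups, see [EH] and [Koe]. Our realization theorem uses a tower of generic splitting fields, in the manner of Merkurjev [Mer]. Lemma 3.4 extends the bound $\dim M(\mathbb R(x,y))\ge2$ of [BKKMP].

## List of notations

Subgroups of profinite groups are closed, and morphisms are continuous. "Almost all" means all but finitely many.

| Symbol | Description |
|---|---|
| $\mathrm{Gal}(K)$, $G_K$ | The absolute Galois group of $K$ and its maximal pro-2 quotient. |
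| $\Delta=\langle x_0\rangle$ | The group of order 2. |
| $F(r)$, $\amalg$ | The free pro-$p$ group of rank $r$, and the coproduct of pro-$p$ groups. |
| $D$, $C$ | The $\Delta$-RAAGs of an edge and of a path on three vertices. |
| $\boldsymbol\theta$, $\Theta$ | A sequence in $\mathbb Z_2$ and its set of cluster points. |
| $\mathcal G(\boldsymbol\theta)$, $\mathcal H(\boldsymbol\theta)$ | The limit group of §1.2 and its subgroup of index two. |
| $X_K$, $M(K)$ | The spaces of orderings and of real places of $K$. |

## 1. Inverse limits of $\Delta$-RAAGs

In this section we define the groups of Theorem 1 and find an invariant which separates them.

### 1.1. Limit coproducts

Let $G_0,G_1,\dots$ be a finite or infinite sequence of finitely generated pro-$p$ groups, with morphisms $\rho_k\colon G_k\to G_0$ for $k\ge1$. Put
$$\mathcal G_N=G_0\amalg G_1\amalg\dots\amalg G_N .$$
Let $\mathcal G_N\to\mathcal G_{N-1}$ be the identity on $G_0,\dots,G_{N-1}$ and $\rho_N$ on $G_N$. We call $\mathcal G=\varprojlim\mathcal G_N$ the *limit coproduct* of these data. For a finite sequence, it is the usual coproduct.

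The group $G_k$ maps to $\mathcal G_N$ by inclusion if $N\geq k$, and by $\rho_k$ if $N<k$. These maps embed $G_k$ in $\mathcal G$, and the images of the $G_k$ generate $\mathcal G$.

**Lemma 1.1.** *Let $Q$ be a finite $p$-group. Restriction identifies $\mathrm{Hom}(\mathcal G,Q)$ with the set of families of morphisms $f_k\colon G_k\to Q$ such that $f_k=f_0\rho_k$ for almost all $k$.*

*Proof.* The transition maps are onto, so every morphism $\mathcal G\to Q$ factors through some $\mathcal G_N$. A morphism $\mathcal G_N\to Q$ is an arbitrary tuple $(f_0,\dots,f_N)$. Its restriction to $G_k$ for $k>N$ is $f_0\rho_k$. ∎

### 1.2. The groups $\mathcal G(\boldsymbol\theta)$

Take $p=2$. We use two $\Delta$-RAAGs:
$$D=\mathbb Z_2^2\rtimes\Delta,\qquad C=\langle t,y_1,y_2,y_3\mid y_j^2=1,\ y_jty_j=t^{-1}\rangle=\mathbb Z_2\rtimes(\Delta\amalg\Delta\amalg\Delta).$$
In $D$, the element $x_0$ inverts $\mathbb Z_2^2$. The morphism $C\to\Delta$ with $t\mapsto1$ and $y_j\mapsto x_0$ has kernel $\langle t\rangle\times F(2)$, where $F(2)=\langle y_1y_2,y_1y_3\rangle$.

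For $\theta\in\mathbb Z_2$, define
$$\rho_\theta\colon C\to D,\qquad t\mapsto(1,\theta)\in\mathbb Z_2^2,\quad y_j\mapsto x_0 .$$

**Definition 1.2.** Let $\boldsymbol\theta=(\theta_k)_{k\ge1}$ be a sequence in $\mathbb Z_2$. The group $\mathcal G(\boldsymbol\theta)$ is the limit coproduct of $G_0=D$ and $G_k=C$, with $\rho_k=\rho_{\theta_k}$. We write $t_k$ for the element $t$ of the $k$-th copy of $C$.

By Lemma 1.1, the maps $D\to\Delta$ and $C\to\Delta$ define a morphism $\varepsilon\colon\mathcal G(\boldsymbol\theta)\to\Delta$. Let $\mathcal H(\boldsymbol\theta)$ be its kernel.

We use the coproduct theorem of [HMMT, §2.3] in the following form. If $H_1\rtimes\Delta$ and $H_2\rtimes\Delta$ are $\Delta$-RAAGs, then so is their coproduct, and the kernel of its natural map to $\Delta$ is $H_1\amalg H_2\amalg\mathbb Z_2$.

**Proposition 1.3.** *We have $\mathcal H(\boldsymbol\theta)=\varprojlim\mathcal H_N$, where*
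$$\mathcal H_N=\mathbb Z_2^2\ \amalg\ \coprod_{k=1}^N\big(\langle t_k\rangle\times F(2)\big)\ \amalg\ F(N).\tag{1}$$
*The group $\mathcal G(\boldsymbol\theta)$ is generated by involutions, and $\varepsilon$ is the only morphism to $\Delta$ which is nontrivial on every involution. In particular, every isomorphism $\mathcal G(\boldsymbol\theta)\to\mathcal G(\boldsymbol\theta')$ maps $\mathcal H(\boldsymbol\theta)$ onto $\mathcal H(\boldsymbol\theta')$.*

*Proof.* Formula (1) follows from the coproduct theorem by induction on $N$. The pro-2 RAAGs $\mathcal H_N$ are torsion-free, hence so is $\mathcal H(\boldsymbol\theta)$. Thus $\varepsilon$ is nontrivial on every involution. The groups $D$ and $C$ are generated by involutions, hence so is $\mathcal G(\boldsymbol\theta)$. This gives uniqueness. ∎

### 1.3. Zassenhaus quotients

**Proposition 1.4.** *Assume that $2^m\ge n\geq 2$ and that $\theta_k\equiv\theta'_k\pmod{2^m}$ for all $k$. Then there is an isomorphism*
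$$\mathcal G(\boldsymbol\theta)/\mathcal G(\boldsymbol\theta)_{(n)}\simeq\mathcal G(\boldsymbol\theta')/\mathcal G(\boldsymbol\theta')_{(n)}$$
*which commutes with $\varepsilon$.*

*Proof.* A surjection of pro-2 groups maps the $n$-th Zassenhaus subgroup onto the $n$-th Zassenhaus subgroup. So both sides are inverse limits of the groups $\mathcal G_N/\mathcal G_{N,(n)}$, which do not depend on the sequence.

The two transition maps $\mathcal G_N\to\mathcal G_{N-1}$ agree on all the standard generators except $t_N$. The two images of $t_N$ differ by $(0,\theta_N-\theta_N')$. This is a $2^m$-th power, so it lies in $\mathcal G_{N-1,(n)}$. Hence the two inverse systems of quotients coincide. ∎

### 1.4. Centralizers and slopes

We recall two facts about a coproduct $H=A_1\amalg\dots\amalg A_r$ of pro-$p$ groups.

- A finitely generated subgroup $U$ of $H$ is the coproduct of a free pro-$p$ group and of subgroups of the form $U\cap A_i^g$ (Herfort–Ribes [HR]).
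- If $g\notin A_i$, then $A_i\cap A_i^g=1$ [RZ, Theorem 9.1.12]. Consequently a coproduct of two nontrivial groups has trivial center.

**Lemma 1.5.** *Assume that each $A_i$ is abelian or of the form $\mathbb Z_p\times F(2)$. Let $g\ne1$ be an element of $H$ with nonabelian centralizer. Then $g$ is conjugate to an element of the central subgroup $\mathbb Z_p$ of a factor $\mathbb Z_p\times F(2)$.*

*Proof.* Choose non-commuting elements $h_1,h_2$ which centralize $g$, and put $U=\langle g,h_1,h_2\rangle$. This group has nontrivial center, so it is not a nontrivial coproduct. It is not procyclic either. By the theorem of Herfort and Ribes, it lies in a conjugate of a factor, which must be $\mathbb Z_p\times F(2)$.

The projection of $U$ to $F(2)$ is a nonabelian free pro-$p$ group, so it has trivial center. Thus $g$ projects trivially. ∎

Let $\Theta\subset\mathbb Z_2\subset\mathbb P^1(\mathbb Q_2)$ be the set of cluster points of $\boldsymbol\theta$. We call its elements the *slopes* of $\boldsymbol\theta$.

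**Theorem 1.6.** *If $\mathcal G(\boldsymbol\theta)\simeq\mathcal G(\boldsymbol\theta')$, then some element of $\mathrm{PGL}_2(\mathbb Q_2)$ maps $\Theta$ onto $\Theta'$.*

*Proof.* Write $\mathcal H=\mathcal H(\boldsymbol\theta)$, and use additive notation in $\mathcal H^{\rm ab}=\varprojlim\mathcal H_N^{\rm ab}$. By (1), the module $\mathcal H_N^{\rm ab}$ is free over $\mathbb Z_2$ and contains
$$\mathbb Z_2^2\oplus\mathbb Z_2t_1\oplus\dots\oplus\mathbb Z_2t_N$$
as a direct summand. For $k>N$, the image of $t_k$ in $\mathcal H_N^{\rm ab}$ is $(1,\theta_k)\in\mathbb Z_2^2$.

Let $\mathcal I\subset\mathcal H^{\rm ab}$ be the image of the set of elements of $\mathcal H$ with nonabelian centralizer. We claim that
$$\mathcal I=\bigcup_{k\ge1}\mathbb Z_2t_k.\tag{2}$$
The inclusion $\supset$ holds because $t_k$ is centralized by a copy of $F(2)$.

Conversely, let $g\ne1$ have nonabelian centralizer. There is $N_0$ such that, for all $N\ge N_0$, the image of $g$ in $\mathcal H_N$ is nontrivial and has nonabelian centralizer. By Lemma 1.5, its class in $\mathcal H_N^{\rm ab}$ is $u_Nt_{k_N}$, with $u_N\neq0$ and $k_N\le N$. Project this class to $\mathcal H_{N_0}^{\rm ab}$. If $k_N>N_0$, the projection lies in $\mathbb Z_2^2$, whereas it must equal $u_{N_0}t_{k_{N_0}}$. So $k_N\le N_0$, and then $(u_N,k_N)=(u_{N_0},k_{N_0})$. This proves (2).

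Each set $\mathbb Z_2t_k$ is compact, and $t_k-(1,\theta_k)$ tends to $0$ in $\mathcal H^{\rm ab}$. Also $\mathbb Z_2t_k\cap\mathbb Z_2^2=0$. Therefore
$$\overline{\mathcal I}\setminus\mathcal I=\{u\cdot(1,\theta)\ :\ u\in\mathbb Z_2\setminus\{0\},\ \theta\in\Theta\}.\tag{3}$$

By Proposition 1.3, an isomorphism $\mathcal G(\boldsymbol\theta)\to\mathcal G(\boldsymbol\theta')$ induces an isomorphism of topological $\mathbb Z_2$-modules $\mathcal H(\boldsymbol\theta)^{\rm ab}\to\mathcal H(\boldsymbol\theta')^{\rm ab}$. It maps the set (3) onto the corresponding set for $\boldsymbol\theta'$. Restrict it to the span of (3) and tensor with $\mathbb Q_2$. We obtain a linear isomorphism between two subspaces of $\mathbb Q_2^2$ which maps the lines of slopes in $\Theta$ onto the lines of slopes in $\Theta'$. It extends to an element of $\mathrm{GL}_2(\mathbb Q_2)$. ∎

## 2. Realization as absolute Galois groups

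The aim of this section is to realize every group $\mathcal G(\boldsymbol\theta)$. We deduce this from a general statement.

**Theorem 2.1.** *Let $p$ be a prime and $E_0$ an uncountable field of characteristic $0$. Let $K_0\subset E_0$ be a countable subfield containing the $p$-th roots of unity. Let $E_1,E_2,\dots$ be a finite or infinite sequence of extensions of $E_0$. Assume that all the groups $\mathrm{Gal}(E_k)$, $k\geq 0$, are finitely generated pro-$p$ groups.*

*Then their limit coproduct $\mathcal G$, taken along the restriction maps $\rho_k\colon\mathrm{Gal}(E_k)\to\mathrm{Gal}(E_0)$, is the absolute Galois group of a countable extension of $K_0$.*

Here the maps $\rho_k$ are defined by fixed inclusions $\overline E_0\subset\overline E_k$ of algebraic closures.

### 2.1. Fields inside a ring of sequences

Consider the ring
$$A=\Big\{(a_k)_{k\ge0}\in\prod_kE_k\ :\ a_k=a_0\text{ for almost all }k\Big\},$$
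with projections $\pi_k\colon A\to E_k$. An element of $A$ is invertible as soon as all its coordinates are nonzero. By Lemma 1.1 and Kummer theory,
$$H^1(\mathcal G,\mathbb F_p)\simeq A^\times/A^{\times p},\tag{4}$$
and this group is countable. If $K\subset A$ is a subfield, we view each $E_k$ as an extension of $K$ through $\pi_k$.

**Lemma 2.2.** *Let $K\subset A$ be a countable subfield. In each of the following cases, there is a countable field $K'$ with $K\subset K'\subset A$ and the stated property.*

1. *If $f\in K[T]$ is irreducible and has a root in every $E_k$, then $f$ has a root in $K'$.*
2. *If a central simple $K$-algebra is split by every $E_k$, then it is split by $K'$.*
3. *If $u\in A^\times$, then $K'$ meets $uA^{\times p}$.*

*Proof.* 1. We have $\pi_kf=\pi_0f$ for almost all $k$. For these $k$, take one and the same root in $E_0$. For the other $k$, take any root in $E_k$. This gives a root $\alpha\in A$, and $K'=K[\alpha]\simeq K[T]/(f)$ is a field.

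2. Let $V$ be a nonempty affine open subset of the Severi–Brauer variety of the algebra. Each base change $V_k=V\times_KE_k$ is an open subset of a projective space over $E_k$. Fix equations for $V$ in an affine space. Let $J$ be the finite set of those $k$ for which $\pi_k$ and $\pi_0$ differ on some coefficient of these equations. For $k\notin J$ we have $V_k=V_0\times_{E_0}E_k$.

Let $k\notin J$ and $0\neq f\in K[V]$. Then $\pi_kf$ is a nonzero regular function on $V_k$. Expanding it in a basis of $E_k$ over $E_0$, we see that its zeros in $V_0(E_0)$ lie in a proper closed subset of $V_0$. There are countably many pairs $(k,f)$, and $E_0$ is uncountable. So some point $P_0\in V_0(E_0)$ avoids all these subsets.

Put $P_k=P_0$ for $k\notin J$. For $k\in J$, choose in the same way a point $P_k\in V_k(E_k)$ at which $\pi_kf$ is nonzero for every $f\neq0$. The $K$-algebra morphism
$$f\mapsto\big((\pi_kf)(P_k)\big)_k$$
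takes values in $A$, because each $f$ involves finitely many coefficients. It sends nonzero elements to units. So it embeds $K(V)$ in $A$, and we take $K'=K(V)$.

3. Only countably many elements of $E_k$ are algebraic over $\pi_kK$. So we can choose $c_0\in E_0^\times$ such that $u_0c_0^p$ is transcendental over $\pi_kK$ for every $k$ with $u_k=u_0$. Put $c_k=c_0$ for these $k$. For the finitely many other $k$, choose $c_k\in E_k^\times$ with $u_kc_k^p$ transcendental over $\pi_kK$. Then $z=uc^p$ lies in $A$, and every nonzero element of $K[z]$ is a unit of $A$. We take $K'=K(z)$. ∎

### 2.2. Proof of Theorem 2.1

Start from the diagonal copy of $K_0$ in $A$. At each stage there are countably many polynomials, algebras and classes to treat. Iterating Lemma 2.2, we obtain a countable field $K$, with $K_0\subset K\subset A$, such that:

- (a) an irreducible polynomial over $K$ with a root in every $E_k$ is linear;
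- (b) a central simple $K$-algebra split by every $E_k$ is split;
- (c) the map $K^\times\to A^\times/A^{\times p}$ is onto.

A polynomial of degree prime to $p$ has a root in every $E_k$. By (a), the field $K$ has no proper finite extension of degree prime to $p$. So $\mathrm{Gal}(K)$ is a pro-$p$ group. Applying (a) to $T^p-a$, and using (c), we get
$$K^\times/K^{\times p}\simeq A^\times/A^{\times p}.\tag{5}$$

Define $\overline A\subset\prod\overline E_k$ in the same way as $A$. By the argument of Lemma 2.2(1), a maximal algebraic extension $\overline K$ of $K$ inside $\overline A$ is algebraically closed. The projections $\overline K\to\overline E_k$ give morphisms $\phi_k\colon\mathrm{Gal}(E_k)\to\mathrm{Gal}(K)$.

Let $K(\alpha)/K$ be a finite Galois extension. For almost all $k$, the projections $\pi_k$ and $\pi_0$ agree on all the conjugates of $\alpha$. For these $k$, the morphisms $\phi_k$ and $\phi_0\rho_k$ induce the same map to $\mathrm{Gal}(K(\alpha)/K)$. By Lemma 1.1, the $\phi_k$ define a morphism
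$$\phi\colon\mathcal G\to\mathrm{Gal}(K).$$

By (4) and (5), it induces a bijection on $H^1(\cdot,\mathbb F_p)$. So it is onto. A class in $H^2(\mathrm{Gal}(K),\mathbb F_p)=\mathrm{Br}(K)[p]$ killed by $\phi^*$ is split by every $E_k$, hence is zero by (b). The five-term exact sequence now gives $H^1(\ker\phi,\mathbb F_p)^{\mathcal G}=0$. As $\mathcal G$ is a pro-$p$ group, $\ker\phi$ is trivial. ∎

### 2.3. Proof of Theorem 1

Let $B$ be a field of characteristic $0$ and $\Gamma$ an ordered abelian group. The algebraic closure of the Hahn field $B((\Gamma))$ is generated by $\overline B$ and by the monomials with exponents in $\Gamma\otimes\mathbb Q$. We have
$$\mathrm{Gal}\big(B((\Gamma))\big)=\mathrm{Hom}\big((\Gamma\otimes\mathbb Q)/\Gamma,\mu\big)\rtimes\mathrm{Gal}(B),\tag{6}$$
where $\mu$ is the group of roots of unity. The first factor acts on the monomials and the second on the coefficients. We refer to [Efr2] for these standard facts.

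**Proposition 2.3.** *For every $\boldsymbol\theta$, there is a countable formally real Pythagorean field $K_{\boldsymbol\theta}$ with $\mathrm{Gal}(K_{\boldsymbol\theta})\simeq\mathcal G(\boldsymbol\theta)$. The Kummer character of $-1$ is $\varepsilon$.*

*Proof.* Let $R$ be the field of real algebraic numbers. Apply Theorem 2.1 to $E_0=E_1=E_2=\math, R$ replaced by $\mathbb R$ in each of the three positions, and to $K_0=R$. We obtain a field $B\supset R$ with $\mathrm{Gal}(B)=\Delta\amalg\Delta\amalg\Delta$. Each of the three generating involutions moves $\sqrt{-1}$. So it restricts to the generator of $\mathrm{Gal}(R)$, and it inverts $\mu$.

Order $\mathbb Q^2$ lexicographically, and identify the group of 2-power roots of unity with $\mathbb Q_2/\mathbb Z_2$. Put
$$\Gamma_0=\mathbb Z_{(2)}^2,\qquad\Gamma_\theta=\{(a,b)\in\mathbb Q^2 : a+\theta b\in\mathbb Z_2\}\supset\Gamma_0 .$$
Then $\mathrm{Hom}(\mathbb Q^2/\Gamma_0,\mu)=\mathbb Z_2^2$. The map $(a,b)\mapsto a+\theta b$ identifies $\mathbb Q^2/\Gamma_\theta$ with $\mathbb Q_2/\mathbb Z_2$. So $\mathrm{Hom}(\mathbb Q^2/\Gamma_\theta,\mu)$ is the submodule $\mathbb Z_2\cdot(1,\theta)$ of $\mathbb Z_2^2$.

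Now take
$$E_0=R((\Gamma_0)),\qquad E_k=B((\Gamma_{\theta_k})).$$
By (6), we have $\mathrm{Gal}(E_0)=D$ and $\mathrm{Gal}(E_k)=C$, and the restriction map is $\rho_{\theta_k}$. The field $E_0$ is uncountable, so Theorem 2.1 provides $K_{\boldsymbol\theta}$.

Its absolute Galois group is generated by involutions. Hence $K_{\boldsymbol\theta}$ is an intersection of real closed fields, and so is formally real and Pythagorean. The character of $-1$ is nontrivial on every involution, so it equals $\varepsilon$ by Proposition 1.3. ∎

**Proposition 2.4.** *If $\theta_k\equiv\theta_k'\pmod4$ for all $k$, then $W(K_{\boldsymbol\theta})\simeq W(K_{\boldsymbol\theta'})$.*

*Proof.* By the Harrison–Cordes criterion [Lam2, Ch. XII, §1], it suffices to find an isomorphism of square class groups which preserves $-1$ and the splitting of quaternion algebras.

The algebra $(a,b)$ splits if and only if the Kummer characters of $a$ and $b$ are the superdiagonal entries of a morphism to the group of upper unitriangular $3\times3$ matrices over $\mathbb F_2$. Such a morphism factors through the third Zassenhaus quotient. So Proposition 1.4, with $n=3$ and $m=2$, gives the required isomorphism. ∎

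*Proof of Theorem 1.* Choose $m$ with $2^m\ge n$, so that $m\geq2$. For $\lambda\in\mathbb Z_2\setminus\{0,1,2\}$, let $\boldsymbol\theta_\lambda$ be the periodic sequence with values
$$0,\quad 2^m,\quad 2\cdot2^m,\quad\lambda\cdot2^m .$$
By Propositions 2.4 and 1.4, the fields $K_{\boldsymbol\theta_\lambda}$ satisfy (1) and (2) of the theorem.

The slopes of $\boldsymbol\theta_\lambda$ are the four displayed points. Their cross-ratio, taken in this order, is an injective function of $\lambda$. An unordered set of four points has at most six cross-ratios. By Theorem 1.6, each isomorphism class of groups therefore arises from at most six values of $\lambda$. Keeping one value per class, we obtain $2^{\aleph_0}$ fields. ∎

## 3. Reduced Witt rings of function fields

This section proves Theorem 2. We first recall some facts from [Lam1].

Let $K$ be formally real. We view orderings as characters $K^\times\to\{\pm1\}$. The space $M(K)$ of places $K\to\mathbb R\cup\{\infty\}$, with the topology of pointwise convergence, is compact Hausdorff. The natural map $\lambda\colon X_K\to M(K)$ is continuous and onto, hence is a quotient map.

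An element $a\in K$ which is finite at every real place defines a continuous function $\hat a\colon M(K)\to\mathbb R$. By the Stone–Weierstrass theorem, these functions are dense in $C(M(K),\mathbb R)$. We need two rules.

**(R1)** *If three orderings have the same real place, then their product is an ordering.* This is part of the Baer–Krull theorem.

**(R2)** *If four orderings have product $1$, then each real place occurs an even number of times among them.* Indeed, by density there is an element $a$ such that $\hat a$ is negative at one given place and positive at the other places which occur.

### 3.1. Real places of Pythagorean fields

Let $K$ be Pythagorean and $L=K(\sqrt{-1})$. Then $L^\times=K^\times\cdot S^1(K)$, where $S^1(K)$ is the group of elements of norm one. This is the subgroup which $\Delta$ inverts. In finite type, the decomposition is a Kummer-dual form of the description of $G_K$ in [HMMT]. In general it has the following topological consequence.

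**Proposition 3.1.** *If $K$ is formally real and Pythagorean, then $M(K)$ has covering dimension at most $1$.*

*Proof.* By Alexandroff's theorem [Eng, §3.2], it suffices to extend to $M(K)$ every continuous map $f\colon Z\to S^1\subset\mathbb C$ defined on a nonempty closed subset $Z$. By Tietze's theorem and density, there are $a,b\in K$ such that $z=\hat a+i\hat b$ satisfies $|z-f|<1$ on $Z$. So $f$ is homotopic to $z/|z|$ on $Z$.

Choose $r\in K^\times$ with $r^2=a^2+b^2$. Then
$$u=\widehat{a/r}+i\,\widehat{b/r}$$
is a continuous map $M(K)\to S^1$, and $z=\hat r u$. On $Z$ the real function $\hat r$ does not vanish. Hence $z/|z|=\pm u$ on $Z$, with a locally constant sign. Since $-1$ is joined to $1$ by a path in $S^1$, the map $f$ is homotopic to $u|_Z$. By Borsuk's homotopy extension theorem, $f$ extends to $M(K)$. ∎

### 3.2. Central pairs

A Witt ring does not determine the real places. It does force some orderings to share a place. The next definition is modelled on the six orderings of a field with Galois group $C$.

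**Definition 3.2.** A pair of orderings $(P_1,Q_1)$ is *central* if there are orderings $P_2,Q_2,P_3,Q_3$ such that $P_1Q_1=P_2Q_2=P_3Q_3$ and $P_1P_2P_3$ is not an ordering.

**Lemma 3.3.** *In any formally real field, the two orderings of a central pair have the same real place.*

*Proof.* Suppose that $\lambda(P_1)\ne\lambda(Q_1)$. By (R2), we have $\{\lambda(P_j),\lambda(Q_j)\}=\{\lambda(P_1),\lambda(Q_1)\}$ for $j=2,3$. So the six orderings split into two triples. Each triple has a single real place and contains one member of each pair. One of the two triples contains an even number of the $Q_j$, so its product is $P_1P_2P_3$. This contradicts (R1). ∎

From now on, $F$ is a formally real field, finitely generated over $\mathbb R$, of transcendence degree $d\ge2$. By Hironaka's theorem, the smooth projective models $N$ of $F$ form a directed system, and each $f\in F$ is a morphism to $\mathbb P^1$ on some model. Every real point of $N$ is the center of a real place. Hence
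$$M(F)=\varprojlim N(\mathbb R).\tag{7}$$

**Lemma 3.4.** *The Čech cohomology group $H^d(M(F),\mathbb F_2)$ is nonzero.*

*Proof.* Each $N(\mathbb R)$ is a nonempty closed $d$-manifold. A transition map $N'(\mathbb R)\to N(\mathbb R)$ is a diffeomorphism over a dense open subset, whose preimage is dense. So it preserves the mod 2 fundamental class. A cohomology class on $N(\mathbb R)$ with value $1$ on the fundamental class therefore stays nonzero on every higher model. We conclude by (7) and the continuity of Čech cohomology. ∎

**Lemma 3.5.** *Let $P\neq Q$ be orderings of $F$ with the same real place. Then $(P,Q)$ is a limit of central pairs.*

*Proof.* Let $f_1,\dots,f_r\in F^\times$, one of which separates $P$ from $Q$. We look for a central pair with the same signs as $(P,Q)$ on the $f_i$.

Choose a model $N$ on which the divisors of the $f_i$ are supported on a divisor with strict normal crossings. Let $\xi\in N(\mathbb R)$ be the common center of $P$ and $Q$. There are regular parameters $z_1,\dots,z_d$ at $\xi$ such that each $f_i$ is a monomial in the $z_j$ times a unit $u_i$. At both $P$ and $Q$, the sign of $u_i$ is that of $u_i(\xi)$. So the set
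$$J=\{j: P(z_j)\ne Q(z_j)\}$$
is nonempty. Fix $j_0\in J$.

Near $\xi$, blow up the smooth subvariety $\{z_j=0,\ j\in J\}$. Let $E$ be the exceptional divisor, or this subvariety itself if $|J|=1$, and let $v$ be its valuation. We have $v(z_j)=1$ for $j\in J$. The functions
$$z_j/z_{j_0}\ \ (j\in J),\qquad z_j\ \ (j\notin J),\qquad u_i$$
are $v$-units. They have the same signs as at $P$ on a nonempty open subset of $E(\mathbb R)$.

This open set has dimension $d-1\ge1$. Choose three distinct points in it, and three orderings of $\mathbb R(E)$ centered at these points. By the Baer–Krull theorem, the $k$-th ordering lifts to two orderings $P_k,Q_k$ of $F$, with
$$P_kQ_k=(-1)^v,\qquad P_k(z_{j_0})=P(z_{j_0}).$$
Then $P_k$ agrees with $P$, and $Q_k$ agrees with $Q$, on all the $z_j$ and $u_i$. So they agree on the $f_i$.

The orderings $P_1,P_2,P_3$ have distinct centers on $E$, hence distinct real places. By (R2), their product is not an ordering. So $(P_1,Q_1)$ is central. ∎

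### 3.3. Proof of Theorem 2

Suppose that $W_{\rm red}(F)\simeq W(K)$. Then $W(K)$ is torsion-free, so $K$ is formally real and Pythagorean.

Orderings correspond to ring morphisms from the Witt ring to $\mathbb Z$. We thus get a homeomorphism $\iota\colon X_F\to X_K$. Four orderings have product $1$ if and only if the sum of their signatures is divisible by $4$ on every form. So $\iota$ and $\iota^{-1}$ preserve this relation. In particular, $\iota$ preserves central pairs.

By Lemma 3.3, the continuous map $\lambda_K\circ\iota$ takes equal values on the two members of a central pair. The space $M(K)$ is Hausdorff, so by Lemma 3.5 this map is constant on the fibers of $\lambda_F$. It induces a continuous map
$$\pi\colon M(F)\to M(K).$$

The fibers of $\pi$ have at most two points. Indeed, suppose that three orderings of $F$ have distinct real places, and that their images under $\iota$ have the same real place. By (R1) in $K$, their product is an ordering. This contradicts (R2) in $F$.

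Since $\pi$ is a map of compact Hausdorff spaces with finite fibers, its higher direct images vanish, and
$$H^d(M(F),\mathbb F_2)=H^d(M(K),\pi_*\mathbb F_2).$$
Sheaf cohomology of a compact Hausdorff space vanishes above its covering dimension; for both facts see [God, Ch. II]. As $d\ge2$, the right-hand side is zero by Proposition 3.1. This contradicts Lemma 3.4. ∎

## 4. An example, and other primes

### 4.1. Two fields

Take
$$\boldsymbol\theta=(0,0,0,0,\dots),\qquad\boldsymbol\theta'=(0,4,0,4,\dots).$$
The fields $K_{\boldsymbol\theta}$ and $K_{\boldsymbol\theta'}$ have isomorphic Witt rings by Proposition 2.4. Both Galois groups are inverse limits of the same $\Delta$-RAAGs $D\amalg C\amalg\dots\amalg C$. Each of these is of finite type, so it is determined by its underlying graph [HMMT, Theorem 1].

In the first limit, the classes $t_k$ converge to one point of $\mathbb Z_2^2$. In the second, they accumulate at two points which span different lines. By Theorem 1.6, the two groups are not isomorphic.

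### 4.2. Proof of Theorem 3

We keep only the RAAG part of the construction. Put $D=\mathbb Z_p^2$ and $C=\langle t\rangle\times F(2)$. For $\theta\in\mathbb Z_p$, let $\rho_\theta$ send $t$ to $(1,\theta)$ and kill $F(2)$. Let $\mathcal G(\boldsymbol\theta)$ be the resulting limit coproduct.

The groups $\mathcal G_N$ now satisfy the hypothesis of Lemma 1.5. So the proofs of Proposition 1.4 and Theorem 1.6 apply, with $p$ in place of $2$ and $\mathcal G(\boldsymbol\theta)$ in place of $\mathcal H(\boldsymbol\theta)$.

Apply Theorem 2.1 to $E_0=\mathbb C$, $E_1=E_2=\mathbb C((\mathbb Z_{(p)}))$ and $K_0=\overline{\mathbb Q}$. This gives a field $B\supset\overline{\mathbb Q}$ with $\mathrm{Gal}(B)=F(2)$. Define $\Gamma_0$ and $\Gamma_\theta$ as in §2.3, with $p$ in place of $2$, and take
$$E_0=\overline{\mathbb Q}((\Gamma_0)),\qquad E_k=B((\Gamma_{\theta_k})).$$
By (6) and Theorem 2.1, the group $\mathcal G(\boldsymbol\theta)$ is the absolute Galois group of a countable field containing $\overline{\mathbb Q}$. We finish as in §2.3, using the slopes $0,\ p^m,\ 2p^m,\ \lambda p^m$ with $p^m\ge n$. ∎

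## References

[BKKMP] T. Banakh, Ya. Kholyavka, K. Kuhlmann, M. Machura, O. Potyatynyk, *The dimension of the space of $\mathbb R$-places of certain rational function fields*, arXiv:1110.5076.

[Brö] L. Bröcker, *Über die Anzahl der Anordnungen eines kommutativen Körpers*, Arch. Math. 29 (1977).

[Cra] T. Craven, *Characterizing reduced Witt rings of fields*, J. Algebra 53 (1978).

[Efr1] I. Efrat, *Free product decompositions of Galois groups over Pythagorean fields*, Comm. Algebra 21 (1993).

[Efr2] I. Efrat, *Valuations, Orderings, and Milnor $K$-Theory*, Amer. Math. Soc., 2006.

[EH] I. Efrat, D. Haran, *On Galois groups over Pythagorean and semi-real closed fields*, Israel J. Math. 85 (1994).

[Eng] R. Engelking, *Theory of Dimensions, Finite and Infinite*, Heldermann, 1995.

[Ers] Yu. Ershov, *Galois groups of maximal 2-extensions*, Mat. Zametki 36 (1984).

[God] R. Godement, *Topologie algébrique et théorie des faisceaux*, Hermann, 1958.

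[HMMT] O. Hamza, C. Maire, J. Mináč, N. D. Tân, *Maximal 2-extensions of Pythagorean fields and Right Angled Artin Groups*, arXiv preprint, 2025.

[HR] W. Herfort, L. Ribes, *Subgroups of free pro-$p$-products*, Math. Proc. Cambridge Philos. Soc. 101 (1987).

[Jac] B. Jacob, *On the structure of Pythagorean fields*, J. Algebra 68 (1981).

[Koe] J. Koenigsmann, *Relatively projective groups as absolute Galois groups*, Israel J. Math. 127 (2002).

[Lam1] T. Y. Lam, *Orderings, Valuations and Quadratic Forms*, CBMS 52, Amer. Math. Soc., 1983.

[Lam2] T. Y. Lam, *Introduction to Quadratic Forms over Fields*, Amer. Math. Soc., 2005.

[Mar] M. Marshall, *Spaces of orderings IV*, Canad. J. Math. 32 (1980).

[Mer] A. Merkurjev, *Simple algebras and quadratic forms*, Izv. Akad. Nauk SSSR Ser. Mat. 55 (1991).

[Min] J. Mináč, *Galois groups of some 2-extensions of ordered fields*, C. R. Math. Rep. Acad. Sci. Canada 8 (1986).

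[MS] J. Mináč, M. Spira, *Witt rings and Galois groups*, Ann. of Math. 144 (1996).

[Pop] F. Pop, *Inertia elements versus Frobenius elements*, Math. Ann. 348 (2010).

[RZ] L. Ribes, P. Zalesskii, *Profinite Groups*, 2nd ed., Springer, 2010.

*Correction to the proof of Proposition 2.3.* Its second sentence is misprinted and should read: "Apply Theorem 2.1 to $E_0=E_1=E_2=\mathbb R$ and $K_0=R$."
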